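\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\sO}{\mathcal O}
\newcommand{\sF}{\mathcal F}
\newcommand{\Eff}{\overline{\mathrm{Eff}}}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Anticanonical bundles positive on rational curves]{On projective varieties whose anticanonical bundles are positive on rational curves}
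\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective variety which is rationally connected. We prove that if every rational curve on $X$ has anticanonical degree at least $2$, then $-K_X$ is big and the pseudoeffective cone of $X$ is spanned by finitely many prime divisors. Nothing is assumed about curves of positive genus. One may also allow finitely many classes of rational curves of degree $1$, and this is optimal. It follows that a rationally connected manifold with nef anticanonical bundle is Fano unless it contains a rational curve of degree $0$ or infinitely many classes of rational curves of degree $1$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

We work over $\C$. By the \emph{degree} of a curve $C$ on a smooth projective variety $X$ of dimension $n$ we mean the integer $-K_X\cdot C$. Campana and Peternell \cite[Problem 11.4]{CP91} asked whether $X$ must be Fano if all of its curves have positive degree, that is, if $-K_X$ is strictly nef. Li, Ou and Yang \cite{LOY} showed that such a variety is rationally connected, as is any $X$ with a strictly nef exterior power $\bigwedge^rT_X$. After work of Gachet \cite{Gac}, Watanabe \cite{Wat} proved that a rationally connected $X$ is Fano if $\bigwedge^rT_X$ is nef for some $r<n$.

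These hypotheses concern all curves on $X$. Once $X$ is rationally connected, one may ask how much positivity is forced by its rational curves alone. The cone theorem does not answer this, since it says nothing about the half-space $K_X\geq0$. One answer is the recent theorem of Jiang and Li \cite{JL}: if the whole tangent bundle is nef on every rational curve, then $X$ is homogeneous. Our main result uses only the degrees of the rational curves.

\begin{theorem}\label{main1}
Let $X$ be a smooth projective rationally connected variety. If $-K_X\cdot C\geq2$ for every rational curve $C\subset X$, then $-K_X$ is big, and the pseudoeffective cone of $X$ is spanned by finitely many prime divisors.
\end{theorem}

As far as we know, even the pseudoeffectivity of $-K_X$ is new here. The number $2$ cannot be replaced by $1$ (Example \ref{examples}). We can nevertheless say precisely which curves of degree $1$ are harmless. Consider the following condition, which holds on every Fano manifold.

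\begin{itemize}
\item[$(*)$] \emph{Every rational curve on $X$ has positive degree, and the rational curves of degree $1$ lie in finitely many numerical classes.}
\end{itemize}

\begin{theorem}\label{main2}
Let $X$ be a smooth projective rationally connected variety satisfying $(*)$. Then:
\begin{enumerate}
\item $-K_X$ is big;
\item the pseudoeffective cone of $X$ is spanned by finitely many prime divisors;
\item every divisor which is nonnegative on all rational curves has a positive multiple which is linearly equivalent to an effective divisor.
\end{enumerate}
\end{theorem}

For Fano manifolds, (2) is due to Birkar, Cascini, Hacon and McKernan \cite{BCHM}. Our proof does not use the minimal model program. It rests on the following inequality. We say that an effective divisor $D$ is \emph{invariant} under a subsheaf $\sF\subset T_X$ if the local sections of $\sF$ preserve the ideal $\sO_X(-D)$.

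\begin{theorem}\label{key}
Let $X$ be a smooth projective variety satisfying $(*)$. Let $\sF\subset T_X$ be a saturated subsheaf, possibly zero, and let $D\neq0$ be an effective divisor invariant under $\sF$. Then there is $c>0$ with the following property. If $u:C\to X$ is a morphism from a smooth projective curve and $u^*T_X$ is ample, then $\beta=u_*[C]$ is a nonnegative combination of classes of rational curves, and
$$c_1(T_X/\sF)\cdot\beta\geq c\,D\cdot\beta .$$
\end{theorem}

When $-K_X$ is nef or ample, inequalities of this kind follow from the positivity of direct images; see Ou \cite{Ou} and Jovinelly, Lehmann and Riedl \cite[Section 2]{JLR}. That method needs nefness on all curves. We replace it with a dimension count at the vertex of a cone of maps.

Bigness leads to a characterization of Fano manifolds.

\begin{theorem}\label{main3}
Let $X$ be a smooth projective rationally connected variety. Suppose that $-K_X$ is nef or, more generally, that $-(K_X+\Delta)$ is nef for some effective $\Q$-divisor $\Delta$ whose non-klt locus has dimension at most $1$. Then $X$ is Fano if and only if it satisfies $(*)$.
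\end{theorem}

We expect that the nefness assumption can be removed, but we do not prove this; see Remark \ref{final}. Here are two situations in which the theorems apply.

\begin{corollary}\label{cor}
Let $X$ be a smooth projective rationally connected variety of dimension $n$. Assume one of the following:
\begin{enumerate}
\item for some $1\leq r<n$, the bundle $\bigwedge^rT_X$ is nef on every rational curve;
\item $K_X$ is negative on every rational curve and is divisible by an integer $m\geq2$.
\end{enumerate}
Then the conclusions of Theorem \ref{main2} hold. If moreover $-K_X$ is nef, then $X$ is Fano.
\end{corollary}

\section{Basic properties of classes of rational curves}

We write $N^1(X)$ and $N_1(X)$ for the real vector spaces of numerical classes of divisors and of curves, and we fix norms on them. The class of a rational curve is \emph{indecomposable} if it is not a sum of two or more classes of rational curves. By induction on the intersection number with an ample divisor, the class of every rational curve is a sum of indecomposable classes.

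The idea of playing rational curves against the hard Lefschetz theorem, used in the next proof, is due to Wi\'sniewski \cite{Wis91,Wis09}.

\begin{proposition}\label{finite}
A smooth projective variety $X$ has only finitely many indecomposable classes of degree at least $2$.
\end{proposition}

\begin{proof}
Let $C$ be a rational curve in such a class, and let $V$ be a component of the normalized space of rational curves containing $C$. We use the standard facts of \cite[II.1, II.2, II.5]{Kol}. The variety $V$ is projective because $[C]$ is indecomposable, and $\dim V\geq-K_X\cdot C+n-3\geq n-1$. Let $U\to V$ be the universal $\P^1$-bundle. By bend-and-break, $U\times_VU\to X\times X$ is finite over the complement of the diagonal. Hence $\dim V+2\leq2n$, so that $-K_X\cdot C\leq n+1$.

Let $V'$ be a resolution of an $(n-1)$-dimensional subvariety of $V$. Put $U'=U\times_VV'$ and $Z=U'\times_{V'}U'$, with evaluation maps $e_1,e_2:Z\to X$. Since $\dim Z=n+1$, we obtain an operator
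$$\Theta=e_{2*}e_1^*:H^\bullet(X,\R)\to H^{\bullet-2}(X,\R).$$
It is nonzero, because it corresponds under the K\"unneth formula to the nonzero effective cycle $(e_1,e_2)_*Z$. Let $D\in N^1(X)$ satisfy $D\cdot C=0$. By the Leray--Hirsch theorem, its pullback to $U'$ comes from $V'$. Thus $e_1^*D=e_2^*D$, and $\Theta$ commutes with multiplication by $D$.

Suppose that $D^k:H^{n-k}(X,\R)\to H^{n+k}(X,\R)$ is bijective for every $k$. If $a\in H^{n-k}(X,\R)$ and $D^{k+1}a=0$, then $D^{k+2}\Theta a=0$, and so $\Theta a=0$. The Lefschetz decomposition now gives $\Theta=0$, a contradiction.

Therefore the polynomial $D\mapsto\prod_k\det(D^k:H^{n-k}\to H^{n+k})$ vanishes on the hyperplane $C^\perp\subset N^1(X)$. It does not vanish on ample classes, so only finitely many hyperplanes occur. Finally, $[C]$ is determined by $C^\perp$ and by its degree, which lies between $2$ and $n+1$.
\end{proof}

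\begin{corollary}\label{uniform}
Assume that $X$ satisfies $(*)$, and let $D$ be a divisor. Then for all sufficiently small $c>0$, the class $-K_X-cD$ is nonnegative on every rational curve.
\end{corollary}

\begin{proof}
There are finitely many indecomposable classes, and $-K_X$ is positive on each of them.
\end{proof}

We will recognize polyhedral cones by a classical criterion; compare \cite{Mir}.

\begin{lemma}\label{convex}
Let $M$ be a closed convex cone in a finite-dimensional real vector space. If $M+\R\alpha$ is closed for every $\alpha\in M$, then $M$ is polyhedral.
\end{lemma}

\begin{proof}
We use induction on the dimension of the space. Let $0\neq\alpha\in M$. The image $M'$ of $M$ modulo $\R\alpha$ is closed. It satisfies the hypothesis, since $M+\R\alpha+\R\alpha'=M+\R(\alpha+\alpha')$ for $\alpha'\in M$. So $M'$ is spanned by the images of some $\alpha_1,\dots,\alpha_s\in M$. A point of $M$ close to $\alpha$ has small image in $M'$. By Carath\'eodory's theorem it can be written as $t\alpha+\sum t_i\alpha_i$ with small $t_i\geq0$, and then $t$ is close to $1$. Thus a neighbourhood of $\alpha$ in $M$ lies in a finitely generated subcone. We conclude by compactness of the unit sphere.
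\end{proof}

\begin{example}\label{examples}
No hypothesis of Theorem \ref{main2} can be omitted.

Let $S$ be the blow-up of $\P^2$ at nine very general points. Its anticanonical curve is elliptic, nef, and meets every other curve. Hence all rational curves on $S\times\P^{n-2}$ have positive degree. The anticanonical divisor of this product is not big, and its pseudoeffective cone is not polyhedral.

On a rational elliptic surface with finitely many sections, the rational curves of degree at most $1$ are the sections and the rational components of fibres. They lie in finitely many classes, but $-K$ is not big. So curves of degree $0$ must be excluded.

Finally, the product of $\P^1$ with an elliptic curve shows that rational connectedness is needed.
\end{example}

\section{Tangent bundles restricted to movable curves}

Let $\Eff(X)\subset N^1(X)$ be the pseudoeffective cone, and let $\Mov(X)\subset N_1(X)$ be its dual, the cone of movable curves \cite{BDPP}. We denote the interior of $\Mov(X)$ by $\Mov^\circ(X)$.

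For $\alpha\in\Mov(X)$ we use the slope $\mu_\alpha(\mathcal E)=c_1(\mathcal E)\cdot\alpha/\operatorname{rk}\mathcal E$. Harder--Narasimhan filtrations exist, and the maximal and minimal slopes are additive under reflexive tensor products \cite{GKP}. Put
$$m(\alpha)=\mu_{\alpha,\min}(T_X).$$
This is a finite concave function on $\Mov(X)$, being an infimum of linear functions. In particular it is continuous on $\Mov^\circ(X)$.

Let $\sF_\alpha\subset T_X$ be the largest term of the Harder--Narasimhan filtration whose graded pieces all have positive slope. The Lie bracket $\bigwedge^2\sF_\alpha\to T_X/\sF_\alpha$ vanishes for slope reasons, so $\sF_\alpha$ is a foliation. By Campana and P\u aun \cite[Theorem 1.1]{CP19}, a foliation with $\mu_{\alpha,\min}>0$ has algebraic leaves with rationally connected closures. Hence, if $\sF_\alpha\neq0$, it is induced by a dominant rational map with rationally connected general fibres.

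We now turn positivity of $m(\alpha)$ into actual curves. Maximizing the volume on a slice is a method of Lehmann and Xiao \cite{LX}, and the use of Siu's inequality follows \cite{BDPP}. Closely related constructions of free curves of higher genus appear in \cite{JLR}.

\begin{proposition}\label{approx}
Let $\alpha\in\Mov^\circ(X)$ with $m(\alpha)>0$. Then $\alpha$ is a limit of positive multiples of classes $u_*[C]$, where $u:C\to X$ is a morphism from a smooth projective curve and $u^*T_X$ is ample.
\end{proposition}

\begin{proof}
We may assume $n\geq2$. The slice $\{B\in\Eff(X):\alpha\cdot B=1\}$ is compact. Let $B$ maximize the volume on it, and put $v=\vol(B)>0$. Then
\begin{equation}\label{volbound}
\vol(B')\leq v\,(\alpha\cdot B')^n\qquad\text{whenever }\alpha\cdot B'>0 .
\end{equation}
Let $\varepsilon>0$ be small. Fujita's approximation theorem \cite[11.4.4]{Laz} gives a birational morphism $\nu:Y\to X$ with $Y$ smooth, and an ample $\Q$-divisor $A$ on $Y$, such that $\nu^*B-A$ is pseudoeffective and $A^n\geq v(1-\varepsilon^2)$.

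Let $N$ be a nef class on a smooth birational model over $Y$, and assume that its pushforward $N_X$ to $X$ is nonzero. Set $t=\varepsilon/(\alpha\cdot N_X)$. Omitting pullbacks from the notation, we have for both signs
$$A^n\pm nt\,A^{n-1}\cdot N\leq\vol(A\pm tN)\leq\vol(B\pm tN_X)\leq v(1\pm\varepsilon)^n .$$
The first inequality is clear for the sign $+$, and is Siu's inequality \cite[2.2.15]{Laz} for the sign $-$. The second holds because volumes do not decrease under pushforward, and the third is \eqref{volbound}. With $\eta=2^n\varepsilon$, it follows that
\begin{equation}\label{twosided}
(1-\eta)\,v\,\alpha\cdot N_X\leq A^{n-1}\cdot N\leq(1+\eta)\,v\,\alpha\cdot N_X .
\end{equation}
In particular $\nu_*A^{n-1}\to v\alpha$ as $\varepsilon\to0$.

Fix an ample divisor $H$ on $X$ such that $T_X(H)$ is globally generated. Let $\mathcal Q$ be a nonzero torsion-free quotient of $\nu^*T_X$, and let $\mathcal Q_X$ be the corresponding torsion-free quotient of $T_X$. On some smooth model over $Y$ they induce a locally free quotient $\mathcal Q'$, and $N=c_1(\mathcal Q')+(n+1)H$ is nef and big. Applying \eqref{twosided} to $N$ and to $H$, we get
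$$c_1(\mathcal Q)\cdot A^{n-1}\geq v\big((1-\eta)\,\alpha\cdot c_1(\mathcal Q_X)-2\eta(n+1)\,\alpha\cdot H\big).$$
Since $\alpha\cdot c_1(\mathcal Q_X)\geq m(\alpha)$, this is positive for all $\mathcal Q$ once $\varepsilon$ is small.

By the Mehta--Ramanathan theorem \cite{MR}, the restriction of $\nu^*T_X$ to a general complete intersection curve of high multiples of $A$ has positive minimal slope. It is therefore ample \cite[6.4.15]{Laz}.
\end{proof}

The next lemma makes the genus negligible compared with the degree. It is known \cite[Section 3]{JLR}; we recall the proof in order to keep track of the class.

\begin{lemma}\label{frob}
Let $u:C\to X$ have class $\beta$, with $u^*T_X$ ample, and let $d\geq1$. For arbitrarily large $q$ there is a morphism $u':C\to X$ of class $q\beta$ such that $H^1(C,u'^*T_X(-Z))=0$ for every effective divisor $Z$ of degree at most $d$.
\end{lemma}

\begin{proof}
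Spread out $X$, $C$, $u$ and line bundles spanning $N^1(X)$ over a finitely generated ring $R\subset\C$. Choose a closed point $s$ of $\operatorname{Spec}R$ at which $E=u_s^*T_{X_s}$ is ample. Let $\mathrm{Fr}:C_s\to C_s$ be a power of Frobenius, of degree $q$, which is linear over the residue field.

By ampleness there is $\delta>0$, independent of $q$, such that every invertible quotient of $\mathrm{Fr}^*E$ has degree at least $\delta q$. By Serre duality, $u_s\circ\mathrm{Fr}$ has the required vanishing once $\delta q>2g(C)-2+d$.

The maps with this vanishing, and with the same degrees on the chosen line bundles, form an open subscheme of the relative Hom scheme. It is nonempty and smooth over $R$ \cite[II.1.7]{Kol}. Hence it has a complex point lying over the inclusion $R\subset\C$.
\end{proof}

\section{Cones of based curves}

This section is devoted to Theorem \ref{key}. We first estimate the cost of tangency to a divisor for rational curves. We then degenerate curves of higher genus to rational ones and compare dimensions.

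\subsection{Rational curves with prescribed tangency}

Let $D\neq0$ be an effective divisor on $X$. Take a log resolution $\nu:Y\to X$ of $D$ which is an isomorphism over $X\setminus D$. Write $\nu^*D=\sum a_jE_j$ and $a=\max a_j$.

\begin{lemma}\label{contact}
Let $x\in X$ be very general. For every class $\beta$ and every $m\geq0$, the morphisms $w:\P^1\to X$ of class $\beta$ with $w(\infty)=x$ and $\ord_0w^*D=m$ form a set which is empty or of dimension at most $-K_X\cdot\beta-m/a$.
\end{lemma}

\begin{proof}
Every $w$ with $w(\infty)\notin D$ lifts uniquely to $\tilde w:\P^1\to Y$. Divide the space of these lifts into countably many smooth irreducible locally closed subsets $S$, on each of which the orders $e_j=\ord_0\tilde w^*E_j$ are constant. Since $x$ is very general, we need only consider those $S$ for which evaluation at $\infty$ is dominant. For them, the fibre over $x$ has dimension $\dim S-n$.

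Let $\tilde w\in S$ be general. Choose local coordinates at $\tilde w(0)$ which include equations $y_j$ of the components $E_j$ through this point. Let $\mathcal E\subset\tilde w^*T_Y$ be the subsheaf of sections $\xi$ with $\ord_0\xi(y_j)\geq e_j$ for all these $j$. It has colength $\sum e_j\geq m/a$, and the tangent space of $S$ at $\tilde w$ lies in $H^0(\P^1,\mathcal E)$.

By generic smoothness, $\mathcal E$ is generated by global sections at $\infty$, so it is nef. As $K_Y-\nu^*K_X$ is effective and does not contain the image of $\tilde w$, we obtain
$$\dim S-n\leq\deg\mathcal E=\deg\tilde w^*T_Y-\sum e_j\leq-K_X\cdot\beta-m/a.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{key}}

Two known ideas enter the proof. Degenerating a curve by moving the branch points of a map to $\P^1$ comes from Graber, Harris and Starr \cite{GHS}, and was applied to one-cycles by Tian and Zong \cite{TZ}. That based maps form a cone under rescaling of the source is familiar from zastava spaces; see \cite{BF}.

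\begin{proof}[Proof of Theorem \ref{key}]
By Corollary \ref{uniform}, we can choose $0<c\leq1/a$ such that $-K_X-cD$ is nonnegative on rational curves. After a finite cover of $C$, we may assume that its genus $g$ is at least $2$. Put $d=2g+3$.

By Lemma \ref{frob}, it suffices to prove the following statement, apply it to $q\beta$, and let $q\to\infty$. \emph{Suppose that some map $u$ of class $\beta$ from a curve of genus $g$ satisfies}
\begin{equation}\label{vanish}
H^1(C,u^*T_X(-Z))=0\quad\text{for all effective $Z$ of degree at most $d$.}
\end{equation}
\emph{Then $\beta$ is a sum of classes of rational curves, and}
\begin{equation}\label{goal}
c_1(\sF)\cdot\beta-n(g+d)\leq-K_X\cdot\beta-c\,D\cdot\beta .
\end{equation}
We will construct a variety $V_0$ whose dimension lies between the two sides of \eqref{goal}.

\smallskip
\emph{Step 1. The cone.}
Let $\mathcal H$ parametrize the tuples $(C,p_1,\dots,p_d,\pi)$, where $(C,p_1,\dots,p_d)$ is a smooth pointed curve of genus $g$ and $\pi:C\to\P^1$ satisfies $\pi^*\infty=\sum p_i$. This is a dense open subset of a vector bundle over the fine moduli space $M_{g,d}$, so it is smooth and irreducible.

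Let $\mathcal M$ parametrize such tuples together with a map $u:C\to X$ of class $\beta$ satisfying \eqref{vanish}. By \eqref{vanish}, the morphism $\mathcal M\to\mathcal H\times X^d$ given by the points $u(p_i)$ is smooth, and so is the evaluation map from the universal curve to $X$. A general $u$ therefore avoids any given subset of codimension $2$. We shrink $\mathcal M$ so that $T_X/\sF$ is locally free along every $u(C)$.

Choose a very general point $x=(x_1,\dots,x_d)\in X^d$ and an irreducible component $\mathcal M_x$ of the fibre over $x$. It is smooth over $\mathcal H$, and hence dominates $M_g$. The group $\C^*$ acts on it by multiplying $\pi$ by scalars.

Let $X\subset\P^N$ be a nondegenerate embedding, fixed before $x$ is chosen. Let $y_0,\dots,y_N$ be the coordinates and $H_0,\dots,H_N$ the corresponding hyperplane sections. For $G\in\{D,H_0,\dots,H_N\}$ we have $x_i\notin G$, and so we obtain a morphism
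$$\delta_G:\mathcal M_x\to\Sym^{G\cdot\beta}\A^1,\qquad\delta_G=\pi_*u^*G .$$
The branch divisor of $\pi$ defines $\mathrm{br}:\mathcal M_x\to\Sym^b\A^1$, where $b=2g-2+2d$. Set
$$\Psi=([C],\mathrm{br},\delta_D):\mathcal M_x\to W=\overline M_g\times\Sym^b\A^1\times\Sym^{D\cdot\beta}\A^1,$$
$$\Psi'=(\Psi,\delta_{H_0},\dots,\delta_{H_N}):\mathcal M_x\to W\times\textstyle\prod_j\Sym^{H_j\cdot\beta}\A^1 .$$

The map $\Psi'$ has finite fibres. Indeed, the branch divisor leaves finitely many choices for $(C,p_1,\dots,p_d,\pi)$, and $\delta_{H_j}$ then leaves finitely many choices for $u^*H_j$. The function $u^*(y_j/y_0)$ is determined by its divisor and by its value at $p_1$.

Let $V$ be the closure of the image of $\Psi'$, and let $\varphi:V\to W$ be the projection. The variety $V$ is stable under $\C^*$, which fixes $[C]$ and contracts every divisor on $\A^1$ to the origin. Hence, for each point of $\overline M_g$, it contains the point above it at which all the divisors are supported at $0$. Fix an irreducible nodal rational curve $C_0$ of arithmetic genus $g$. Then
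$$V_0=\varphi^{-1}\big([C_0],\,b[0],\,(D\cdot\beta)[0]\big)$$
is nonempty.

\smallskip
\emph{Step 2. The lower bound.}
A section of $u^*\sF(-\sum p_i)$ defines a first-order deformation of $u$ which fixes $(C,p_1,\dots,p_d,\pi)$ and $x$. Since $D$ is invariant, this deformation multiplies a local equation of $u^*D$ by a unit. It therefore lies in the kernel of $d\Psi$. By Riemann--Roch, this kernel has dimension at least $c_1(\sF)\cdot\beta-n(g+d)$ at every point.

By generic smoothness, the same bound holds for the general fibre of $\Psi$. As $\Psi'$ has finite fibres, it holds for the general fibre of $\varphi$, and hence for every nonempty fibre. Thus
\begin{equation}\label{lower}
\dim V_0\geq c_1(\sF)\cdot\beta-n(g+d).
\end{equation}

\smallskip
\emph{Step 3. The points of $V_0$.}
Let $v\in V_0$. Choose a smooth pointed curve $(\Gamma,o)$ and a morphism $\Gamma\setminus\{o\}\to\mathcal M_x$ whose composition with $\Psi'$ tends to $v$ at $o$. We apply stable reduction for maps and take the minimal resolution. After a finite base change, this gives a smooth surface $\mathcal C\to\Gamma$ with reduced nodal central fibre $\mathcal C_o$, to which $\pi$, $u$ and the $p_i$ extend. The stable model of $\mathcal C_o$ is $C_0$, so all components of $\mathcal C_o$ are rational. In particular $\beta$ is a sum of classes of rational curves.

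Let $\mathcal C\to\mathcal C'\to\P^1\times\Gamma$ be the Stein factorization. The second map is finite of degree $d$. It is unramified over the generic point of $\P^1\times\{o\}$, because $\mathcal C_o$ is reduced. Its branch divisor meets $\P^1\times\{o\}$ only at $0$, because $\mathrm{br}$ tends to $b[0]$. By purity of the branch locus, it is \'etale over $(\P^1\setminus\{0\})\times\{o\}$, which is simply connected.

Consequently exactly $d$ components of $\mathcal C_o$ dominate $\P^1$, each of them isomorphically. Their images in $\mathcal C'$ each meet exactly one section $p_i$. Let $u_i:\P^1\to X$ be the restriction of $u$ to the component corresponding to $p_i$, and let $\beta_i$ be its class.

We claim that $u_i(\infty)=x_i$. The surface $\mathcal C'$ is smooth at $p_i(o)$. The limits of the $\delta_{H_j}$ are divisors on $\A^1$, so near $p_i(o)$ the divisor of the rational function $u^*(y_j/y_0)$ on $\mathcal C'$ is supported on the central fibre. This function is therefore a unit times a power of a local parameter of $\Gamma$. Along the section $p_i$ it equals the nonzero constant $(y_j/y_0)(x_i)$, so the exponent is zero. Hence the rational map $\mathcal C'\dashrightarrow X$ is regular at $p_i(o)$, with value $x_i$. This proves the claim.

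For $z\in\P^1$, let $\gamma_z$ be the sum of the classes $u_*[R]$, where $R$ runs through the components of $\mathcal C_o$ contracted to $z$ by $\pi$. Each $\gamma_z$ is zero or a sum of classes of rational curves. The regularity just proved gives $\gamma_\infty=0$, so
\begin{equation}\label{sum}
\beta=\sum_i\beta_i+\sum_{z\in\A^1}\gamma_z .
\end{equation}
For $G\in\{D,H_0,\dots,H_N\}$, the corresponding coordinate of $v$ is
\begin{equation}\label{limit}
\delta_G(v)=\sum_iu_i^*G+\sum_{z\in\A^1}(G\cdot\gamma_z)[z].
\end{equation}
To see this, write $u^*G=G^h+G^v$ on $\mathcal C$, with $G^h$ horizontal over $\Gamma$ and $G^v$ supported on $\mathcal C_o$. As $x_i\notin G$, every component of $G^v$ is contracted by $\pi$. The multiplicity of $\delta_G(v)$ at $z$ is the contribution to $G^h\cdot\mathcal C_o$ of the points over $z$. The part of $G^v$ over $z$ has intersection number $0$ with $\mathcal C_o$. So this multiplicity equals $\sum_i\ord_zu_i^*G+G\cdot\gamma_z$, as asserted.

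\smallskip
\emph{Step 4. The upper bound.}
Put $m_i=\ord_0u_i^*D$, and let $k$ be the number of points $z\neq0$ with $\gamma_z\neq0$. Condition $(*)$, and formula \eqref{limit} for $G=D$, give
\begin{equation}\label{relations}
k\leq\sum_{z\neq0}(-K_X\cdot\gamma_z),\qquad\sum_im_i+D\cdot\gamma_0=D\cdot\beta .
\end{equation}
There are countably many possibilities for the $\beta_i$, the $m_i$, the class $\gamma_0$ and the list of the $k$ other nonzero classes $\gamma_z$. Once these are fixed, \eqref{limit} expresses $v$ as an algebraic function of the maps $u_i$ and of the $k$ points $z$. By Lemma \ref{contact}, \eqref{sum} and \eqref{relations}, such points $v$ lie in a set of dimension at most
\begin{align*}
\sum_i(-K_X\cdot\beta_i-c\,m_i)+k
&\leq-K_X\cdot\beta+K_X\cdot\gamma_0-c\sum_im_i\\
&\leq-K_X\cdot\beta-c\Big(D\cdot\gamma_0+\sum_im_i\Big)\\
&=-K_X\cdot\beta-c\,D\cdot\beta .
\end{align*}
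Since $\C$ is uncountable, this bounds $\dim V_0$. Together with \eqref{lower}, it proves \eqref{goal}.
\end{proof}

\section{Projective manifolds with few rational curves of small degree}

Until the end of the proof of Theorem \ref{main2}, we assume that $X$ is rationally connected and satisfies $(*)$. We begin by showing that its tangent bundle is positive in all movable directions.

\begin{proposition}\label{nowall}
We have $m(\alpha)>0$ for every $\alpha\in\Mov^\circ(X)$. Consequently:
\begin{enumerate}
\item every class in $N^1(X)$ which is nonnegative on rational curves is pseudoeffective, and $-K_X$ is big;
\item for $\sF$, $D$ and $c$ as in Theorem \ref{key}, the class $c_1(T_X/\sF)-cD$ is pseudoeffective.
\end{enumerate}
\end{proposition}

\begin{proof}
A very free rational curve can be deformed away from any subset of codimension $2$, so $m\geq1$ on its class. By concavity, $m$ is positive somewhere on $\Mov^\circ(X)$. Suppose that it is not positive everywhere there. Then some $\alpha\in\Mov^\circ(X)$ has $m(\alpha)=0$ and is a limit of interior classes with $m>0$.

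For this $\alpha$ we have $\sF_\alpha\neq T_X$ and $c_1(T_X/\sF_\alpha)\cdot\alpha=0$. Since $\sF_\alpha$ is zero or algebraically integrable, it annihilates a nonconstant rational function. The divisor of zeros $D$ of this function is nonzero and invariant. Proposition \ref{approx} and Theorem \ref{key} give, in the limit,
$$0=c_1(T_X/\sF_\alpha)\cdot\alpha\geq c\,D\cdot\alpha>0,$$
which is absurd.

Thus Proposition \ref{approx} applies to every class in $\Mov^\circ(X)$. Theorem \ref{key} and duality now give (2) and the first half of (1). By Corollary \ref{uniform}, $-K_X-cH$ is then pseudoeffective for an ample divisor $H$ and some $c>0$. So $-K_X$ is big.
\end{proof}

Polyhedrality will follow from the next estimate.

\begin{proposition}\label{error}
For every nonzero $\alpha\in\Mov(X)$ there is a constant $\kappa$ with the following property. For each effective $\R$-divisor $P$ there is an effective $\R$-divisor $P'$ such that
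$$\alpha\cdot P'=0\qquad\text{and}\qquad\|P-P'\|\leq\kappa\,\alpha\cdot P .$$
\end{proposition}

We fix some notation for its proof. Put $\sF=\sF_\alpha$. It has rank $k\geq1$, because $-K_X\cdot\alpha>0$. If $D\neq0$ is effective and invariant under $\sF$, then Proposition \ref{nowall}(2) gives $c\,D\cdot\alpha\leq c_1(T_X/\sF)\cdot\alpha\leq0$. Hence $D\cdot\alpha=0$.

Choose smooth projective varieties $Y$ and $T$, a birational morphism $\nu:Y\to X$, and a morphism $f:Y\to T$ with rationally connected general fibres which induces $\sF$. The variety $T$ may be a point. By flattening, we may assume that $\nu$ contracts every $f$-exceptional prime divisor, that is, every prime divisor whose image in $T$ has codimension at least $2$.

Let $\Phi$ be a very general fibre of $f$, and let $A$ be a very ample divisor on $Y$. For $B\in N^1(Y)$, put
$$\alpha(B)=\alpha\cdot\nu_*B,\qquad h(B)=B\cdot A^{k-1}\cdot\Phi .$$
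If $B$ is effective and vertical over $T$, then $\nu_*B$ is invariant, so $\alpha(B)=0$. Since the smooth fibres of $f$ are rationally connected, a $\Q$-divisor which is numerically trivial on $\Phi$ is $\Q$-linearly equivalent to a vertical one. Therefore $\alpha(B)$ depends only on the class of $B|_\Phi$.

We denote by $\tilde P$ the strict transform on $Y$ of a prime divisor $P\subset X$.

\begin{lemma}\label{horizontal}
There is $c'>0$ such that $\alpha\cdot P\geq c'h(\tilde P)$ for all but finitely many prime divisors $P\subset X$.
\end{lemma}

\begin{proof}
We first show that if $B$ runs through a set of divisors on $Y$ with $\alpha(B)$ bounded above, then $r=h^0(\Phi,B|_\Phi)$ is bounded.

As $\operatorname{Pic}Y$ is countable, base change holds at $\Phi$ for all $B$. We may add to $B$ the pullback of an ample divisor on $T$ without changing $\alpha(B)$ or $r$. We can thus find a subspace $U\subset H^0(Y,B)\subset H^0(X,\nu_*B)$ of dimension $r$ which restricts injectively to a general leaf of $\sF$.

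Outside a subset of codimension $2$, the foliation $\sF$ is regular. There we filter $U\otimes\sO_X$ by the order of vanishing at a point along the leaf through that point. This filtration is finite, and its $j$-th graded piece embeds in $\sO_X(\nu_*B)\otimes\Sym^j\sF^*$. Let $r_j$ be the rank of this piece. Taking degrees with respect to $\alpha$ gives
$$0\leq\sum_jr_j\big(\alpha(B)-j\,\mu_{\alpha,\min}(\sF)\big).$$
We have $\sum r_j=r$ and $r_j\leq\binom{k+j-1}{j}$. So the average $\frac1r\sum jr_j$ tends to infinity with $r$. Since $\mu_{\alpha,\min}(\sF)>0$, the number $r$ is bounded.

Now suppose that the lemma fails. Then there are distinct prime divisors $P_i$ with $h_i=h(\tilde P_i)>0$ and $\alpha\cdot P_i/h_i\to0$. We may choose $\Phi$ so that the divisors $\tilde P_i|_\Phi$ pairwise have no common component. After passing to a subsequence, the classes $\tilde P_i|_\Phi/h_i$ converge to the class of $M|_\Phi$, for some $\R$-divisor $M$ on $Y$ with $h(M)=1$ and $\alpha(M)=0$.

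Asymptotic multiplicities along prime divisors are lower semicontinuous on the pseudoeffective cone \cite[III.1.7]{Nak}. So the negative part of the divisorial Zariski decomposition of $M|_\Phi$ is zero, while $M|_\Phi\not\equiv0$. By \cite[V.1.12]{Nak}, if a pseudoeffective $\R$-divisor $L$ is not numerically equivalent to its negative part, then $h^0(\lfloor tL\rfloor+A')$ is unbounded in $t$ for some ample $A'$.

Hence $h^0(\Phi,B_t|_\Phi)$ is unbounded for $B_t=\lfloor tM\rfloor+\ell A$, where $\ell$ is a large fixed integer. But $\alpha(B_t)$ is bounded, which contradicts the first part of the proof.
\end{proof}

\begin{lemma}\label{vertical}
There is a constant $\kappa'$ such that for every prime divisor $P\subset X$ there is an effective $\Q$-divisor $P'$ with $\alpha\cdot P'=0$ and $\|P-P'\|\leq\kappa'h(\tilde P)$.
\end{lemma}

\begin{proof}
If $T$ is a point, take $P'=0$. If $\tilde P$ is vertical, take $P'=P$. We assume from now on that neither is the case.

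Let $E_1,\dots,E_s$ be the prime divisors on $Y$ which map onto divisorial components of the discriminant of $f$. Let $\gamma_i\in N_1(Y)$ be the intersection of $A^{k-1}$ with a general fibre of $E_i\to f(E_i)$. Consider the linear map
$$\lambda:N^1(Y)\to N^1(\Phi)\oplus\R^s\oplus N^1(T),\qquad B\mapsto\big(B|_\Phi,\ (B\cdot\gamma_i)_i,\ f_*(B\cdot A^k)\big).$$

We claim that $\ker\lambda\subset\ker\nu_*$. A class $B\in\ker\lambda$ is vertical. So $B\equiv f^*G+\sum b_iE_i+E$, where $G$ is an $\R$-divisor on $T$ and $E$ is $f$-exceptional. Cut the preimage of a general complete intersection curve in $T$ by $k-1$ general members of $|A|$. We obtain a fibred surface which is disjoint from $E$.

Since $B\cdot\gamma_i=0$ for all $i$, the part of $\sum b_iE_i$ lying in any one fibre of this surface has self-intersection zero. By Zariski's lemma, it is a multiple of that fibre. After changing $G$ and $E$, we may thus assume that all $b_i$ vanish. Put $e=A^k\cdot\Phi$. Then $eG\equiv f_*(B\cdot A^k)\equiv0$. Hence $\nu_*B\equiv\nu_*E=0$, which proves the claim. It follows that $\|\nu_*B\|$ is bounded by a constant times $\|\lambda(B)\|$.

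Now let $G=\frac1ef_*(\tilde P\cdot A^k)$, represented by an effective $\Q$-divisor on $T$. Put $B=\tilde P-f^*G$ and $P'=\nu_*f^*G$. Then $P'$ is effective, $\alpha\cdot P'=0$ and $P-P'=\nu_*B$. It remains to bound the three components of $\lambda(B)$ by a constant times $h(\tilde P)$.

The first is an effective class on $\Phi$ of $A$-degree $h(\tilde P)$, and the third is zero. For the second, note that $B\cdot\gamma_i=\tilde P\cdot\gamma_i\geq0$ for all $i$. Since $f$ is flat over a general point of $f(E_i)$, the class $A^{k-1}\cdot\Phi$ is a combination, with positive integer coefficients, of the $\gamma_j$ with $f(E_j)=f(E_i)$. Therefore $B\cdot\gamma_i\leq h(\tilde P)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{error}]
By additivity we may assume that $P$ is prime. Lemmas \ref{horizontal} and \ref{vertical} treat all but finitely many $P$. For each of the others, take $P'=P$ if $\alpha\cdot P=0$ and $P'=0$ otherwise, and enlarge $\kappa$.
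\end{proof}

We can now deduce the results stated in the introduction.

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
Theorem \ref{main1} is a special case of Theorem \ref{main2}, and assertion (1) of the latter is contained in Proposition \ref{nowall}.

To prove (2), let $0\neq\alpha\in\Mov(X)$. We claim that $\Mov(X)+\R\alpha$ is the set of classes $\delta\in N_1(X)$ which are nonnegative on all effective $P'$ with $\alpha\cdot P'=0$. One inclusion is clear. Conversely, for such a $\delta$, Proposition \ref{error} gives a constant $t$ with $\delta\cdot P\geq-t\,\alpha\cdot P$ for every effective $P$. This means that $\delta+t\alpha\in\Mov(X)$.

In particular $\Mov(X)+\R\alpha$ is closed. By Lemma \ref{convex}, the cone $\Mov(X)$ is polyhedral, and hence so is $\Eff(X)$.

We may assume that $X$ has Picard number at least $2$. Every extremal ray of $\Eff(X)$ then has the form $\Eff(X)\cap\alpha^\perp$ with $0\neq\alpha\in\Mov(X)$. Write a generator as a limit of effective classes $P_i$. The effective classes $P_i'$ of Proposition \ref{error} lie on the ray and have the same limit. So the ray contains a nonzero effective divisor. Being extremal, it contains a prime divisor. This proves (2).

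A divisor as in (3) is pseudoeffective by Proposition \ref{nowall}. By (2), it is numerically equivalent to an effective $\Q$-divisor. Since $H^1(X,\sO_X)=0$, the two are $\Q$-linearly equivalent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
A Fano manifold satisfies $(*)$. Conversely, assume $(*)$. By Theorem \ref{main2}, we can write $-K_X\sim_\Q A+B$ with $A$ ample and $B$ effective. For a small rational number $\varepsilon>0$, put $\Delta'=(1-\varepsilon)\Delta+\varepsilon B$. Then $-(K_X+\Delta')$ is ample, and the non-klt locus of $\Delta'$ is contained in that of $\Delta$.

Let $Z$ be the subscheme defined by the multiplier ideal $\mathcal J(\Delta')$. Nadel's vanishing theorem \cite[9.4.8]{Laz} gives $H^2(X,\mathcal J(\Delta'))=0$. Since $H^1(X,\sO_X)=0$, we get $H^1(Z,\sO_Z)=0$. As $\dim Z\leq1$, every curve in $Z$ has arithmetic genus $0$ and is therefore rational.

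We apply the cone theorem for arbitrary effective boundaries \cite[Theorem 1.1]{Fuj}. Because $-(K_X+\Delta')$ is ample, it says that the Mori cone of $X$ is spanned by the Mori cone of the non-lc locus of $\Delta'$ together with finitely many rational curves. The non-lc locus lies in $Z$. So the Mori cone of $X$ is spanned by finitely many rational curves, and $-K_X$ is positive on each of them. By Kleiman's criterion, $-K_X$ is ample.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
It suffices to see that every rational curve has degree at least $2$. In case (2) this is clear. In case (1), write the pullback of $T_X$ to the normalization of the curve as $\bigoplus\sO(a_i)$, with $a_1\geq\dots\geq a_n$. The differential of the normalization map shows that $a_1\geq2$. By hypothesis the sum of the last $r$ of the $a_i$ is nonnegative. Since $r<n$, this gives $a_2+\dots+a_n\geq0$.
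\end{proof}

\begin{remark}\label{final}
By Theorem \ref{main2}, a rationally connected manifold satisfying $(*)$ carries an effective $\Q$-divisor $\Delta$ with $-(K_X+\Delta)$ ample. By Theorem \ref{main3}, it can fail to be Fano only if the non-klt locus of every such $\Delta$ has dimension at least $2$. Our argument uses curves through general points of $X$, and it does not exclude this possibility. We conjecture that it never occurs: \emph{a smooth projective rationally connected variety is Fano if and only if it satisfies $(*)$.}
\end{remark}

\end{document}
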